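\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fa}{{\mathfrak a}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\title{Components of every multiplicity\\
in Hilbert schemes of smooth curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that on every smooth projective variety of dimension at least
three in characteristic zero, the Hilbert scheme of smooth connected
curves has infinitely many irreducible components of any prescribed
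multiplicity. The proof combines an explicit multiple curve with
complexes of line bundles and deformation theory.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$. For a
smooth projective variety $W$ over $k$, let $\Hilb^{sc}W$ be the Hilbert
scheme of smooth connected curves in $W$.

In 1962 Mumford~\cite{mumford} found an irreducible component of
$\Hilb^{sc}\PP^3$ which is nowhere reduced. Many further examples in
projective spaces have followed, see \cite{ko}, \cite{dan}, \cite{cik},
\cite{nasu2} and the references there. They lead to two questions. On
which varieties $W$ does this pathology occur, and which multiplicities
can the components have? Mukai and Nasu~\cite{mn} constructed generically
non-reduced components for uniruled threefolds which contain a suitable
surface with a $(-1)$-curve, and Nasu~\cite{nasu1} completed the case of
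Fano threefolds of Picard number one. Their method exhibits an obstructed
first order deformation. It needs rational curves in $W$, and it does not
aim at the multiplicity. Vakil~\cite{vakil} realized every singularity
type on Hilbert schemes of smooth curves, but in projective spaces whose
dimension is not prescribed. Our main result answers both questions in
dimension at least three.

\begin{theorem}\label{main}
Let $W$ be a smooth projective variety of dimension at least $3$ and let
$m\ge 1$. Then $\Hilb^{sc}W$ has infinitely many irreducible components
at whose general point $[C]$
\[
\widehat{\cO}_{\Hilb W,[C]}\;\simeq\; k[[t,u_1,\dots,u_N]]/(t^m),
\]
where $N$ is the dimension of the component. In particular, these
components have multiplicity $m$.
\end{theorem}

The theorem applies to $\PP^3$, and equally to Calabi--Yau threefolds,
abelian varieties and varieties of general type. The bound on the
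dimension cannot be lowered, since the Hilbert scheme of plane curves is
smooth.

We first realize the singularity at a non-reduced curve, and then move it
to a smooth one. The second step works for arbitrary sheaves.

\begin{theorem}\label{transfer}
Let $F$ be a coherent sheaf on a smooth projective threefold $X$. There
are smooth connected curves $C\subset X$ of arbitrarily large degree such
that $\widehat{\cO}_{\Hilb X,[C]}$ and the hull of the deformation functor
of $F$ become isomorphic after adjoining finitely many power series
variables to each.
\end{theorem}

It follows that every singularity of the Hilbert scheme of subschemes of
dimension $\le1$ in $X$, including the Hilbert scheme of points, appears
on $\Hilb^{sc}X$ up to a smooth factor. Vakil~\cite[Section 2]{vakil} asks
whether all singularity types appear on the Hilbert scheme of curves in
$\PP^3$. We do not settle that question. Theorem~\ref{main} gives, over
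$k$, all types represented by a ring of embedding dimension one.

The proofs use the following two techniques.

\vspace{1mm}
(1) Starting from $F$, we repeatedly take kernels and cokernels of maps
from sums of very negative line bundles, until we arrive at the twisted
ideal sheaf of a smooth curve. Each step changes the deformation space
only by a smooth factor. Comparisons of this kind are known in special
situations. Kleppe~\cite{kleppe} compares space curves with reflexive
sheaves of rank two, and Joyce and Song~\cite{js} replace sheaves on
Calabi--Yau threefolds by their syzygy bundles.

\vspace{1mm}
(2) We use the construction of B\u{a}nic\u{a} and Forster~\cite{bf} to
obtain a structure $Z$ of multiplicity $m+1$ on a smooth curve, given by
$y=x^{m+1}=0$ away from one degenerate point. For reasons of degree, the
polynomial $x^{m+1}$ cannot split when $Z$ is deformed. On the other
hand, the degenerate point marks a double root $t$ of this polynomial.
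The condition
\[
(x-t)^2\ \hbox{ divides }\ x^{m+1}
\]
is equivalent to $t^m=0$, and this is the source of the equation in
Theorem~\ref{main}. That multiple curves can form non-reduced components
in $\PP^3$ is known from the work of Martin-Deschamps and
Perrin~\cite{mdp} on extremal curves. The degree obstruction to splitting
a double curve appears in Dr\'ezet's paper~\cite{drezet}.

\section{From sheaves to smooth curves}

In this section we prove Theorem~\ref{transfer}. To reach varieties of
higher dimension we must allow the threefold to move, so we work over a
base.

\subsection{Deformations of sheaves}

Let $X$ be a smooth projective variety with a very ample line bundle
$\cO(1)$. Let $\Lambda$ be a power series ring over $k$, possibly
$\Lambda=k$, and fix a formal deformation of $(X,\cO(1))$ over $\Lambda$.
For every artinian local $\Lambda$-algebra $A$ with residue field $k$ we
get a scheme $X_A$. A deformation over $A$ of a sheaf $F$ on $X$, or of a
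subscheme $Z\subset X$, is understood to be an $A$-flat one on $X_A$. We
write $R_F$ and $R_Z$ for the hulls of these functors in the sense of
Schlessinger~\cite{schl}. The functor of $Z$ is prorepresented by $R_Z$.

We write $R\sim R'$ if two complete local $\Lambda$-algebras become
isomorphic after adjoining finitely many power series variables to each.
This holds for the hulls of two functors related by a smooth morphism. An
object is called {\it unobstructed} if its functor is smooth, that is, if
its hull is a power series ring over $\Lambda$. A {\it small extension}
is a surjection $A\to A'$ whose kernel $J$ satisfies $\fm_AJ=0$.

We recall the following facts, see \cite[IV.3]{illusie}. If a deformation
$G_{A'}$ of a sheaf $G$ lifts to $A$, then its liftings form a torsor
under $\Ext^1(G,G)\otimes J$. Let $F_A$ and $G_A$ be given. The sequence
$0\to G\otimes J\to G_A\to G_{A'}\to0$ shows that a class
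$f'\in\Ext^i(F_{A'},G_{A'})$ lifts to $\Ext^i(F_A,G_A)$ if and only if an
obstruction in $\Ext^{i+1}(F,G)\otimes J$ vanishes. If $G_A$ is changed by
$e\in\Ext^1(G,G)\otimes J$, this obstruction changes by $\pm e\circ f$,
where $f$ is the reduction of $f'$ to $X$.

\begin{lemma}\label{line}
A line bundle which extends to the given formal deformation of $X$ is
unobstructed. So is $P=\bigoplus_i\cO(-a_i)$, provided that
$H^1(\cO(a_i-a_j))=0$ for $i\ne j$.
\end{lemma}

\begin{proof}
Any deformation of the line bundle differs from the given one by the
exponential of a class in $H^1(\fm_A\cO_{X_A})$. Since $X_A$ is smooth and
proper over $A$ in characteristic $0$, the modules $H^i(\cO_{X_A})$ are
free and commute with base change \cite[Th\'eor\`eme 5.5]{deligne}. Hence
these classes lift along surjections $A\to A'$. For the second assertion,
note that $\Ext^1(P,P)$ consists of diagonal matrices. By induction on the
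length of $A$, every deformation of $P$ is a sum of deformations of its
summands.
\end{proof}

\begin{lemma}\label{step}
Let $P$ be an unobstructed vector bundle and let $f:P\to F$ be surjective
with kernel $F'$, or injective with cokernel $F'$. If
\begin{equation}\label{vanishing}
\Ext^1(P,F)=0\quad\hbox{and}\quad\Ext^2(F,P)=0,
\end{equation}
then $R_F\sim R_{F'}$.
\end{lemma}

\begin{proof}
Let $D$ be the functor of deformations $f_A:P_A\to F_A$ of $f$. It has a
hull by Schlessinger's criterion, as for a single sheaf. The kernel,
respectively the cokernel, of $f_A$ is a deformation of $F'$. It suffices
to show that both $D\to\Def F$ and $D\to\Def F'$ are smooth. The first map
is smooth because $P$ is unobstructed and $\Ext^1(P,F)=0$.

For the second, let $A\to A'$ be a small extension, and let $f_{A'}$ and a
lifting $F'_A$ of $F'_{A'}$ be given. Choose a lifting $P_A$. If $f$ is
surjective, the obstruction to lifting the inclusion $F'_{A'}\to P_{A'}$
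lies in $\Ext^1(F',P)\otimes J$. By the exact sequence
\[
\Ext^1(P,P)\to\Ext^1(F',P)\to\Ext^2(F,P)=0
\]
it vanishes for a suitable choice of $P_A$. The cokernel of the lifted
inclusion is flat and gives $F_A$. If $f$ is injective, the obstruction to
lifting the class of the extension $0\to P_{A'}\to F_{A'}\to F'_{A'}\to0$
lies in $\Ext^2(F',P)\otimes J$. It is removed in the same way, using
\[
\Ext^1(P,P)\to\Ext^2(F',P)\to\Ext^2(F,P)=0 .
\]
The middle term of the lifted extension gives $F_A$.
\end{proof}

The next lemma is well known, compare \cite[Section 6]{kollar}.

\begin{lemma}\label{ideal}
Let $Z\subset X$ have codimension at least $2$, and let $L$ be an
unobstructed line bundle. Then $R_{I_Z\otimes L}\sim R_Z$.
\end{lemma}

\begin{proof}
A deformation $F_A$ of $I_Z\otimes L$ has a finite locally free
resolution, so it has a determinant $L_A$, which is a deformation of $L$.
Away from $Z$ there is a canonical isomorphism $F_A\to L_A$. It extends to
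a map on $X_A$, since $L_A$ has depth at least $2$ along $Z$. On the
closed fiber this map is the inclusion $I_Z\otimes L\subset L$. So it is
injective with flat cokernel, and $F_A=I_{Z_A}\otimes L_A$ for a unique
deformation $Z_A$ of $Z$. Thus $\Def(I_Z\otimes L)=\Def Z\times\Def L$.
\end{proof}

\subsection{The curve attached to a sheaf}

Theorem~\ref{transfer} is the case $\Lambda=k$ of the following
proposition.

\begin{proposition}\label{curve}
Let $\dim X=3$, and let $F$ be a coherent sheaf whose determinant extends
to the given formal deformation of $X$. Let $\Sigma$ be a finite set of
integers. Then there are smooth connected curves $C\subset X$ of
arbitrarily large degree with $R_C\sim R_F$ and $H^1(I_C(j))=0$ for all
$j\in\Sigma$.
\end{proposition}

\begin{proof}
For any coherent sheaf $G$ we have
\[
\Ext^1(\cO(-a),G)=H^1(G(a)),\qquad
\Ext^2(G,\cO(-a))=H^1(G(a)\otimes\omega_X)^* .
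\]
So (\ref{vanishing}) holds whenever $P$ is a sum of line bundles $\cO(-a)$
with $a$ large enough in terms of the target sheaf.

Let a twist of $F$ be generated by sections $\sigma_i$, and let $\cO(1)$
be generated by sections $\ell_j$. For any exponents $e_{ij}$ the products
$\ell_j^{e_{ij}}\sigma_i$ define a surjection onto $F$ from a sum $P$ of
line bundles $\cO(-a)$. If the exponents are large and far apart, then
Lemmas~\ref{line} and~\ref{step} apply, and we may replace $F$ by the
kernel. We are free to add further such summands to $P$. After three
steps we have a vector bundle $E$ of rank at least $3$ with $R_E\sim R_F$.

If the rank exceeds $3$, then a general section of $E(a)$, $a\gg0$,
vanishes nowhere, and we may replace $E$ by $E/\cO(-a)$. So we may assume
that $E$ has rank $3$. By Bertini's theorem a general section $s_1$ of
$E(a)$, $a\gg0$, has a finite reduced zero scheme $\Delta$. Put
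$G=E/\cO(-a)$. Now let $b\gg0$, let $s_2$ be a general section of $E(b)$,
and let $C$ be the zero scheme of $s_1\wedge s_2$.

On $X\setminus\Delta$, the scheme $C$ is the zero scheme of a general
member of a space of sections generating the rank $2$ bundle $G(b)$. So it
is smooth of codimension $2$ there. At a point of $\Delta$ the section
$s_2$ does not vanish, and $C$ is defined by two of the three components
of $s_1$ in a frame containing $s_2$. These are part of a regular system
of parameters. Hence $C$ is a smooth curve. Its degree is that of
$c_2(G(b))$ and tends to infinity with $b$. The Hilbert--Burch theorem
gives an exact sequence
\[
0\to\cO(-b)\to G\to I_C\otimes L\to0,\qquad L=(\det E)(a+b).
\]
The line bundle $L$ is a twist of $(\det F)^{-1}$, so it is unobstructed.
By Lemmas~\ref{step} and~\ref{ideal} we have
$R_E\sim R_G\sim R_{I_C\otimes L}\sim R_C$.

Finally, for fixed $j$ and $b\gg0$ the groups
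\[
H^1(E\otimes L^{-1}(j)),\qquad H^2(L^{-1}(j-a)),\qquad H^2(L^{-1}(j-b))
\]
vanish by Serre duality. Therefore $H^1(I_C(j))=0$. The case $j=0$ shows
that $C$ is connected.
\end{proof}

\subsection{Varieties of higher dimension}

In this subsection $W$ is a fixed smooth projective variety of dimension
$n\ge3$ with a very ample line bundle $\cO(1)$. Deformations are embedded
deformations in $W$ over artinian local $k$-algebras.

\begin{lemma}\label{flag}
Let $Z\subset Y\subset W$ be closed subschemes with $Y$ smooth and
$H^1(I_{Z/Y}\otimes N_{Y/W})=0$. Then the forgetful map from deformations
of the pair $Z\subset Y$ to deformations of $Z$ is smooth.
\end{lemma}

\begin{proof}
Let $Z_{A'}\subset Y_{A'}$ and a lifting $Z_A$ over a small extension be
given. Lift a regular sequence of local equations of $Y_{A'}$ to the ideal
of $Z_A$. This gives local flat liftings of $Y_{A'}$ which contain $Z_A$.
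Such liftings form a torsor under $I_{Z/Y}\otimes N_{Y/W}\otimes J$, so a
global one exists.
\end{proof}

\begin{lemma}\label{threefold}
There is a smooth threefold $X\subset W$, cut out by $n-3$ sections of
powers of $\cO(1)$, such that $\Hilb W$ is smooth at $[X]$.
\end{lemma}

\begin{proof}
We cut down one dimension at a time, starting with $Y=W$. Suppose that $Y$
is a smooth variety of dimension at least $4$ and that $\Hilb W$ is smooth
at $[Y]$. Let $Y'\in|\cO_Y(a)|$ be smooth, with $a\gg0$. Deformations of
the pair $Y'\subset Y$ map smoothly to deformations of $Y$. Indeed, the
line bundle of a deformation of the divisor $Y'$ lifts by
Lemma~\ref{line}, and its section lifts because $H^1(\cO_Y(a))=0$. They
also map smoothly to deformations of $Y'$ by Lemma~\ref{flag}, because
$H^1(N_{Y/W}(-a))=0$. So $\Hilb W$ is smooth at $[Y']$.
\end{proof}

\section{Construction}

Let $X$ be a smooth projective threefold with a formal deformation over
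$\Lambda$ as above, and let $m\ge2$. We will produce a non-reduced curve
$Z\subset X$ with $R_Z\sim\Lambda[t]/(t^m)$. There are four steps:
\begin{itemize}
\item[(1)] Define $Z$ and show that its sheets cannot separate.
\item[(2)] Compute the first order deformations of $Z$.
\item[(3)] Construct a family over the scheme $t^m=0$ which contains all
of them.
\item[(4)] Show that this family does not extend further.
\end{itemize}

\subsection{The multiple curve}

Proposition~\ref{curve}, applied to $F=\cO_X$, gives an unobstructed
smooth connected curve $\Gamma\subset X$. Let $I$ be its ideal sheaf and
fix a point $p\in\Gamma$. A nowhere vanishing section of a high twist of
$I/I^2$ gives an exact sequence
\[
0\to M\to I/I^2\to L\to0
\]
in which $M$ and $L$ are line bundles on $\Gamma$ with $\deg M\ll0$ and
$\deg L\gg0$. So we may assume that
\begin{equation}\label{positive}
\deg L>0\quad\hbox{and}\quad H^1(L^i\otimes M^{-1})=0\ \hbox{ for all }
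i\ge1 .
\end{equation}

We define ideals $I_2\supset\dots\supset I_m$ such that locally
$I_j=(y,x^j)$, where $I=(x,y)$ and $y$ generates $M$. Let $I_2$ be the
kernel of $I\to L$. Given $I_j$, there is an exact sequence
\[
0\to L^j\to I_j/II_j\to M\to0,
\]
where $L^j$ is the image of $I^j$. By (\ref{positive}) we can choose a
splitting $I_j/II_j=L^j\oplus M$. For $j<m$, let $I_{j+1}$ be the kernel
of the projection $I_j\to L^j$. For $j=m$, let $I_Z$ be the kernel of
\[
I_m\to L^m\oplus M\to L^m(p).
\]
Here $L^m\to L^m(p)$ is the inclusion and $M\to L^m(p)$ is any map which
does not vanish at $p$. Such a map exists by (\ref{positive}).

Near a point of $\Gamma\setminus\{p\}$ we then have
\begin{equation}\label{generic}
I=(x,y),\qquad I_Z=(y,\;x^{m+1})
\end{equation}
for suitable local coordinates $x,y,z$. Near $p$ we have, after
multiplying $y$ by a unit,
\begin{equation}\label{special}
I=(x,y),\qquad I_m=(y,x^m),\qquad I_Z=(xy,\;y^2,\;yz-x^m),
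\end{equation}
where $x,y,z$ is a regular system of parameters at $p$. Note that
\begin{equation}\label{power}
x^{m+1}=z\cdot xy-x\cdot(yz-x^m),
\end{equation}
and that $I^{m+1}\subset I_Z$ everywhere. The generators of $I_Z$ in
(\ref{special}) are the maximal minors of
\[
\begin{pmatrix} y&x&0\\ x^{m-1}&z&y\end{pmatrix}.
\]
So $Z$ is Cohen--Macaulay, and $\widehat\cO_{Z,p}$ is a free
$k[[z]]$-module with basis $1,x,\dots,x^{m-1},y$. We write its elements as
\[
h=h_0+h_1x+\dots+h_{m-1}x^{m-1}+h_my,\qquad h_i\in k[[z]].
\]

\begin{lemma}\label{rigid}
Every $\cO_X$-linear map $\psi:I^{m+1}\to\cO_Z$ has its image in
$I_m/I_Z$.
\end{lemma}

\begin{proof}
Suppose that the induced map $\bar\psi:I^{m+1}\to\cO_X/I_m$ is not zero.
The $I$-adic filtration of $\cO_X/I_m$ has the quotients
$L^0,\dots,L^{m-1}$. So the leading term of $\bar\psi$ is a non-zero map
$S^{m+1}(I/I^2)\to L^i$ for some $i<m$. In the coordinates
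(\ref{generic}), let $\mu$ be a monomial of degree $m$ in $x$ and $y$.
Then $x\psi(y\mu)=y\psi(x\mu)=0$. Hence $\psi(y\mu)$ is a multiple of
$x^m$, and $\bar\psi(y\mu)=0$. The leading term therefore factors through
a non-zero map $L^{m+1}\to L^i$. This contradicts $\deg L>0$.
\end{proof}

\subsection{The tangent space}

Let $N_Z=\mathcal{H}om(I_Z,\cO_Z)$. A vector field $v$ on $X$ induces the
section $g\mapsto v(g)$ of $N_Z$. Let $\Theta\subset T_X$ be the sheaf of
vector fields with $v(I)\subset I$. We consider the subsheaves
\[
\cV=\hbox{image of }\Theta\quad\subset\quad
N^+=\{\varphi\in N_Z\mid\varphi(I^{m+1})=0\}.
\]
For a germ $\varphi$ of $N_Z$ at $p$ we put
$\gamma=\varphi(yz-x^m)$ and $\xi=\varphi(x^{m+1})$.

\begin{lemma}\label{local}
\begin{itemize}
\item[$\mathrm{(i)}$] For every germ $\varphi$ of $N_Z$ at $p$, the
coefficients $\gamma_0$, $\xi_1$ and $\xi_m$ are divisible by $z$.
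\item[$\mathrm{(ii)}$] We have $\cV=N^+$ away from $p$. A germ of $N^+$ at
$p$ lies in $\cV$ if and only if $\gamma_{m-1}$ is divisible by $z$.
\item[$\mathrm{(iii)}$] $H^1(\cV)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $\alpha=\varphi(xy)$ and $\beta=\varphi(y^2)$. The identity
$z\cdot y^2=y\cdot(yz-x^m)+x^{m-1}\cdot xy$ and (\ref{power}) give
\begin{equation}\label{syzygy}
z\beta=y\gamma+x^{m-1}\alpha,\qquad \xi=z\alpha-x\gamma .
\end{equation}
Recall that $x^m=zy$ in $\cO_Z$. The coefficient of $y$ in the first
equation reads $z\beta_m=\gamma_0+z\alpha_1$. The second equation gives
$\xi_1=z\alpha_1-\gamma_0$ and $\xi_m=z(\alpha_m-\gamma_{m-1})$.

(ii) In the coordinates (\ref{generic}), $\varphi$ lies in $N^+$ if and
only if $\varphi(x^{m+1})=0$ and $x^m\varphi(y)=0$. It is then induced by
$h\,\partial_y$ with $h\in I$, so it lies in $\cV$.

At $p$ we may pass to completions. For $v\in\Theta$ we have
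\[
\gamma=z\,v(y)+y\,v(z)-mx^{m-1}v(x)
\]
with $v(x)\in I$, so $z$ divides $\gamma_{m-1}$. Conversely, let
$\varphi\in N^+$. Then $z\alpha=x\gamma$, and by (\ref{syzygy}) the germ
$\varphi$ is determined by $\gamma$. The equation $z\alpha=x\gamma$ shows
that $z$ divides $\gamma_0,\dots,\gamma_{m-2}$. Moreover
\[
0=z\varphi(x^my)=zx^{m-1}\alpha=x^m\gamma=z\gamma_0y,
\]
so $\gamma_0=0$. If $z$ also divides $\gamma_{m-1}$, then $\gamma$ is a
$k[[z]]$-linear combination of $zx,\dots,zx^{m-1}$ and $y$. These are the
values of $\gamma$ for the vector fields
$x\partial_y,\dots,x^{m-1}\partial_y$ and $\partial_z$ in $\Theta$.

(iii) For $i\ge1$ let $\cV_i\subset\cV$ be the image of $I^iT_X$. Then
$\cV_{m+1}=0$, and $\cV/\cV_1$ is supported at $p$ by the proof of (ii).
Both $\cV_i/\cV_{i+1}$ and $L^i\otimes M^{-1}$ are quotients of
$S^i(I/I^2)\otimes T_X|_\Gamma$. For $1\le i\le m$ they agree away from
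$p$, because in the coordinates (\ref{generic}) the section induced by
$v\in I^iT_X$ kills $x^{m+1}$ and is determined by $v(y)\in x^i\cO_Z$. So
$\cV_i/\cV_{i+1}$ is an extension of $L^i\otimes M^{-1}$ by a sheaf
supported at $p$. Now use (\ref{positive}).
\end{proof}

\begin{proposition}\label{tangent}
Away from $p$, every $\varphi\in H^0(N_Z)$ is locally induced by a vector
field. The normal components of these vector fields along $\Gamma$ define
a section $\sigma(\varphi)\in H^0(N_\Gamma)$, and the sequence
\[
0\to H^0(N^+)\to H^0(N_Z)\stackrel{\sigma}{\longrightarrow}H^0(N_\Gamma)
\]
is exact.
\end{proposition}

\begin{proof}
In the coordinates (\ref{generic}) we have $\varphi(x^{m+1})=cx^m$ for
some function $c$, by Lemma~\ref{rigid}. So $\varphi$ is induced by
\begin{equation}\label{field}
\frac{c}{m+1}\,\partial_x+\varphi(y)\,\partial_y .
\end{equation}
For any vector field $v$ we have $v(x^{m+1})=(m+1)x^mv(x)$ and
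$v(x^my)=x^mv(y)$ in $\cO_Z$. So $v$ induces a section of $N^+$ if and
only if $v\in\Theta$, that is, if and only if its normal component is
zero. Thus $\sigma(\varphi)$ is well defined on $\Gamma\setminus\{p\}$,
and it vanishes if and only if $\varphi(I^{m+1})=0$ away from $p$. As $Z$
has no embedded points, this means that $\varphi\in H^0(N^+)$.

It remains to see that $\sigma(\varphi)$ has no pole at $p$. Take the
coordinates (\ref{special}) and put $y^\circ=y-x^m/z$. Where $z\ne0$, the
functions $x$ and $y^\circ$ are as in (\ref{generic}), and
$y^\circ\equiv y$ modulo $I^2$. By Lemma~\ref{rigid} we have
$\xi=\xi_my=(\xi_m/z)x^m$. Also $\varphi(y^\circ)=\gamma/z$. By
(\ref{field}), the values of $\sigma(\varphi)$ on $x$ and $y$ are
$\xi_m/((m+1)z)$ and $\gamma_0/z$. Both are regular by
Lemma~\ref{local}(i).
\end{proof}

\subsection{A family of deformations}

Define $r\in k[x,t]$ by
\begin{equation}\label{double}
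(x-t)^2\,r=x^{m+1}-(m+1)t^mx+mt^{m+1}.
\end{equation}
The right-hand side does have a double root at $x=t$. Then
$r\equiv x^{m-1}$ modulo $t$, and
\[
q:=(x-t)\,r=x^m+tx^{m-1}+\dots+t^{m-1}x-mt^m .
\]
Let
\[
\fa_t=\big((x-t)y,\;y^2,\;yz-q\big)
\]
be the ideal of maximal minors of
\[
\begin{pmatrix} y&x-t&0\\ r&z&y\end{pmatrix}.
\]
Substitute for $x,y,z$ any liftings to $X_A$ of the coordinates
(\ref{special}), and for $t$ any element $\tau\in\fm_A$. The resulting
ideal $\fa_\tau$ defines a flat deformation of $Z$ near $p$, because the
Hilbert--Burch relations lift. The polynomial (\ref{double}) lies in
$\fa_t$, since it equals $z\cdot(x-t)y-(x-t)(yz-q)$. If $\tau^m=0$, then
where $z$ is invertible we get
\[
\fa_\tau=(y-q/z,\;x^{m+1})\quad\hbox{and}\quad(x,\;y-q/z)=(x,y).
\]

Let $\Gamma_A$ be a deformation of $\Gamma$ and let $\tau\in\fm_A$ satisfy
$\tau^m=0$. We say that a deformation $Z_A$ of $Z$ has {\it type
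$(\Gamma_A,\tau)$} if its ideal has the following local forms:
\begin{itemize}
\item[(a)] near a point other than $p$ it is $(y,x^{m+1})$, for some
generators $x,y$ of the ideal of $\Gamma_A$;
\item[(b)] near $p$ it is $\fa_\tau$, for some liftings $x,y,z$ of the
coordinates (\ref{special}) such that $x,y$ generate the ideal of
$\Gamma_A$.
\end{itemize}

\begin{lemma}\label{lift}
Let $A\to A'$ be a small extension with kernel $J$, and let
$(\Gamma_{A'},\tau')$ be the reduction of $(\Gamma_A,\tau)$. Then every
deformation of type $(\Gamma_{A'},\tau')$ lifts to one of type
$(\Gamma_A,\tau)$. The translate of such a lifting by an element of
$H^0(\cV)\otimes J$ has the same type.
\end{lemma}

\begin{proof}
Local liftings of the required type exist: lift $x$ and $y$ to the ideal
of $\Gamma_A$, and lift $z$ arbitrarily. A local section $v$ of
$\Theta\otimes J$ defines an automorphism $1+v$ of $\cO_{X_A}$ which
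preserves the ideal of $\Gamma_A$. It preserves the type of a local
lifting, and translates it by the image of $v$ in $\cV\otimes J$. This
proves the second assertion, and also its local version.

Choose local liftings on an open cover in which only one member contains
$p$. On the overlaps their ideals contain $I_{\Gamma_A}^{m+1}$. So their
differences form a cocycle with values in $N^+\otimes J$, which equals
$\cV\otimes J$ there. By Lemma~\ref{local}(iii) we can translate the local
liftings by sections of $\cV\otimes J$ so that they glue.
\end{proof}

Since $\Gamma$ is unobstructed, $R_\Gamma=\Lambda[[u_1,\dots,u_l]]$ with
$l=h^0(N_\Gamma)$. Put
\[
S=R_\Gamma[[t,s_1,\dots,s_e]],\qquad e=h^0(\cV),\qquad B=S/(t^m).
\]
The universal deformation of $\Gamma$ induces a formal deformation
$\Gamma_B$.

\begin{proposition}\label{family}
There is a formal deformation of $Z$ over $B$, of type $(\Gamma_B,t)$,
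whose Kodaira--Spencer map
\[
\kappa:\big(\fm_B/(\fm_B^2+\fm_\Lambda B)\big)^*\to H^0(N_Z)
\]
is bijective.
\end{proposition}

\begin{proof}
By Lemma~\ref{lift} there is a deformation of this type over
$B/(\fm_B^2+\fm_\Lambda B)$. As $m\ge2$, the source of its
Kodaira--Spencer map $\kappa$ has the basis
$\partial_{u_i},\partial_t,\partial_{s_j}$. By (a), away from $p$ the
curves $Z$ and $\Gamma$ are locally moved by the same vector field. So
$\sigma\circ\kappa$ is the Kodaira--Spencer map of $\Gamma_B$. It sends
the $\partial_{u_i}$ to a basis of $H^0(N_\Gamma)$, and it kills
$\partial_t$ and the $\partial_{s_j}$. By Proposition~\ref{tangent},
$\kappa(\partial_t)$ and the $\kappa(\partial_{s_j})$ lie in $H^0(N^+)$.

In these last directions $\Gamma$ does not move, so the coordinates in (b)
vary by a vector field in $\Theta$. Hence
$\kappa(\partial_{s_j})\in H^0(\cV)$. Modulo $\cV$, the germ of
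$\kappa(\partial_t)$ at $p$ is obtained by differentiating the generators
of $\fa_t$ at $t=0$. This gives $\gamma=\pm x^{m-1}$. By
Lemma~\ref{local}(ii), the space $H^0(N^+)/H^0(\cV)$ is one-dimensional
and is spanned by $\kappa(\partial_t)$.

After translating the deformation by a suitable element
$\sum\varphi_j\otimes s_j$ with $\varphi_j\in H^0(\cV)$, we may assume
that the $\kappa(\partial_{s_j})$ form a basis of $H^0(\cV)$. Then
$\kappa$ is bijective. Lemma~\ref{lift} extends the deformation
successively to all $B/\fm_B^i$.
\end{proof}

\subsection{The obstruction}

\begin{proposition}\label{hull}
$R_Z\simeq S/(t^m)$.
\end{proposition}

\begin{proof}
The family of Proposition~\ref{family} gives a map $R_Z\to B$ which is
bijective on cotangent spaces over $\Lambda$, and hence surjective. Lifting
the variables $u_i,t,s_j$ to $R_Z$, we can write $R_Z=S/K$ with
$K\subset(t^m)$, in such a way that $R_Z\to B$ is the natural map.

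Suppose that $K\ne(t^m)$. Then $K\subset t^m\fm_S$. Put
$A=k[t]/(t^{m+1})$ and $A'=k[t]/(t^m)$. The map $S\to A$ which kills
$\fm_\Lambda$, the $u_i$ and the $s_j$ factors through $R_Z$. So we get a
deformation $Z_A\subset X\times\Spec A$ whose reduction $Z_{A'}$ has type
$(\Gamma\times\Spec A',t)$.

The ideal of $Z_{A'}$ contains $I^{m+1}$ away from $p$. It does so at $p$
as well, because $\cO_{Z_{A'}}$ is filtered by copies of $\cO_Z$ and so has
no sections supported at $p$. Restriction to $Z_A$ therefore defines an
$\cO_X$-linear map
\[
\psi:I^{m+1}\to t^m\cO_{Z_A}\simeq\cO_Z .
\]
Near $p$, take coordinates for $Z_{A'}$ as in (b), and lift them to
$\tilde x,\tilde y\in I\otimes A$ and $\tilde z$. Since
$\tilde x^{m+1}-x^{m+1}\in I^{m+1}\otimes tA$, the image of
$\tilde x^{m+1}$ in $\cO_{Z_A}$ is $t^m\psi(x^{m+1})$.

The ideal $\fa_t$ formed with $\tilde x,\tilde y,\tilde z$ defines a second
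flat lifting of $Z_{A'}$ near $p$. The difference of the two liftings is a
germ $\varphi$ of $N_Z$: if $g\in I_Z$ is lifted to $\tilde g\in\fa_t$,
then $t^m\varphi(g)$ is the image of $\tilde g$ in $\cO_{Z_A}$. By
(\ref{double}), for $g=x^{m+1}$ we may take
$\tilde g=\tilde x^{m+1}-(m+1)t^m\tilde x$. Hence
\[
\xi=\varphi(x^{m+1})=\psi(x^{m+1})-(m+1)x .
\]
By Lemma~\ref{rigid} we have $\psi(x^{m+1})\in k[[z]]\,y$. So
$\xi_1=-(m+1)$, which is not divisible by $z$. This contradicts
Lemma~\ref{local}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X\subset W$ be a threefold as in Lemma~\ref{threefold}, cut out by
hypersurfaces of degrees $a_1,\dots,a_{n-3}$. If $n=3$, then $X=W$. The
ring $\Lambda=\widehat\cO_{\Hilb W,[X]}$ is a power series ring, and we use
the universal deformation of $X$ over it.

If $m=1$, let $F=\cO_X$. If $m\ge2$, let $F=I_Z$ for the curve $Z$
constructed above. In both cases $\det F$ is trivial, and
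$R_F\sim\Lambda[t]/(t^m)$ by Lemmas~\ref{line} and~\ref{ideal} and
Proposition~\ref{hull}. Proposition~\ref{curve} gives smooth connected
curves $C\subset X$ of arbitrarily large degree with
\[
R_C\sim\Lambda[t]/(t^m)\quad\hbox{and}\quad
H^1(I_{C/X}\otimes N_{X/W})=\bigoplus_jH^1(I_{C/X}(a_j))=0 .
\]
As a $k$-algebra, $R_C$ prorepresents the deformations of the pair
$C\subset X$ in $W$. By Lemma~\ref{flag} it is a power series ring over
$R=\widehat\cO_{\Hilb W,[C]}$. So some power series ring over $R$ is
isomorphic to a power series ring over $k[t]/(t^m)$.

Let $\fn$ be the nilradical of $R$. By faithful flatness, $R/\fn$ is
regular, $\fn^m=0$, and $\fn^i/\fn^{i+1}$ is free of rank one over $R/\fn$
for $0\le i<m$. Send $t$ to a generator of $\fn$, and $u_1,\dots,u_N$ to
liftings of a regular system of parameters of $R/\fn$. The resulting map
\[
k[[t,u_1,\dots,u_N]]/(t^m)\to R
\]
is bijective on the graded pieces of the filtrations by powers of $t$ and
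of $\fn$. So it is an isomorphism.

The three conditions on the nilradical hold on a Zariski open neighborhood
of $[C]$ in $\Hilb^{sc}W$. Hence $[C]$ lies on a single irreducible
component, and the completed local ring has the stated form at a general
point of this component. Since the degree of $C$ is unbounded, we obtain
infinitely many such components.
\end{proof}

\end{document}
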